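\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\bP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\fF}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}

\title{A Multilinear Mikhlin Theorem for Arbitrary Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Multilinear Fourier multipliers, degenerate singularities, Brascamp--Lieb conditions}
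\subjclass{42B15, 42B20}

\begin{document}

\begin{abstract}
We study multilinear multipliers on $\R^d$ whose symbols obey Mikhlin conditions relative to an arbitrary subspace $\Gamma$ of $\{\xi_1+\dots+\xi_n=0\}$. Put $\theta_j=\min(\frac12,\frac1{p_j'})$ for $j<n$ and $\theta_n=\min(\frac12,\frac1p)$. Under H\"older scaling, all these operators map $L^{p_1}\times\dots\times L^{p_{n-1}}$ into $L^p$ if
\[
\dim V<\sum_{j=1}^n\theta_j\dim\pi_jV\qquad\text{for every nonzero subspace }V\subseteq\Gamma,
\]
and some of them do not if one of these inequalities is strictly reversed. Taking all $\theta_j=\frac12$ gives the minimal non-degeneracy condition, which was left open by Demeter, Pramanik and Thiele. It is necessary and sufficient for the wave packet model in all cases, and for the multipliers themselves if $d=1$, if $n\le4$, or if $\Gamma$ is rational.
\end{abstract}

\maketitle

\section{Introduction}

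Mikhlin's theorem asserts that a symbol satisfying $|\partial^\alpha m(\xi)|\lesssim|\xi|^{-|\alpha|}$ is a multiplier of $L^p(\R^d)$ for $1<p<\infty$. To describe its multilinear versions, fix $n\ge3$ and $d\ge1$, and write
\[
\Sigma=\{\xi\in(\R^d)^n:\xi_1+\dots+\xi_n=0\},\qquad \pi_j\xi=\xi_j .
\]
A bounded function $m$ on $\Sigma$ defines the operator
\[
T_m(f_1,\dots,f_{n-1})(x)=\int m(\xi)\prod_{j<n}\hat f_j(\xi_j)e^{2\pi ix\cdot\xi_j}\,d\xi_1\dots d\xi_{n-1}.
\]
By a \emph{H\"older tuple} we mean exponents $1<p_1,\dots,p_{n-1}\le\infty$ and $0<p<\infty$ with $\frac1p=\sum_{j<n}\frac1{p_j}$. The estimate of interest, for Schwartz functions, is
\begin{equation}\label{eq:holder}
\|T_m(f_1,\dots,f_{n-1})\|_p\lesssim\prod_{j<n}\|f_j\|_{p_j}.
\end{equation}
For a nonempty closed null set $Z\subset\Sigma$, let $\cM(Z)$ be the class of smooth functions on $\Sigma\setminus Z$ such that
\[
|\partial^\alpha m(\xi)|\le C_\alpha\dist(\xi,Z)^{-|\alpha|}\quad\text{for all }\alpha .
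\]
For $Z=\{0\}$, estimate \eqref{eq:holder} holds for every H\"older tuple \cite{CM,KS,GT}. The bilinear Hilbert transform of Lacey and Thiele \cite{LT} has a symbol for which $Z$ is a line. For which subspaces $\Gamma\subsetneq\Sigma$, and for which exponents, does \eqref{eq:holder} hold for all $m\in\cM(\Gamma)$?

\medskip

We first recall the known answers.

Muscalu, Tao and Thiele \cite{MTT} treated $d=1$ and $k=\dim\Gamma<n/2$, assuming that $\Gamma$ is a graph over any $k$ of the coordinates. Still for $d=1$, Vandanjon \cite{Va} recently allowed $\Gamma$ to be a graph over only some of the $k$-tuples of coordinates. Her range of exponents is described by convex combinations of those $k$-tuples.

When $d\ge2$, the rank $k/d$ need not be an integer, and it is no longer enough to know which frequencies determine the others. Demeter, Pramanik and Thiele \cite{DPT} considered generic subspaces with $k/d<n/2$, in the local $L^2$ range. They assume the graph property together with the solvability of certain auxiliary linear systems, and they comment that the minimal non-degeneracy conditions, for their theorem or even for their approach, are ``probably very hard to find''. Zhang \cite{Zh} extended their results on fractional rank, again under non-degeneracy hypotheses. Particular degenerate operators with $d=2$ are studied in \cite{DT}.

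In the negative direction, Lacey \cite{La} showed that the restriction $p\ge2/3$ is intrinsic to the model sums for $n=3$, $d=k=1$. For $d=1$, Kesler \cite{Ke} found unbounded symbols for certain non-degenerate subspaces of dimension at least $\frac n2+1$. Another example of his, for a degenerate line, is extended in \cite[Section 7]{Va}.

\medskip

Here we make no assumption on the position of $\Gamma$. Given $\theta\in(0,\frac12]^n$, consider the condition
\begin{equation}\label{eq:BL}
\dim V<\sum_{j=1}^n\theta_j\dim\pi_jV\qquad\text{for every subspace }\{0\}\ne V\subseteq\Gamma .
\end{equation}
This is the strict form of the finiteness criterion for discrete Brascamp--Lieb inequalities \cite{BCCT2}. It amounts to finitely many linear inequalities, so it is open in $\theta$.

\begin{theorem}\label{thm:main}
Let $\Gamma\subsetneq\Sigma$ be any subspace. Given a H\"older tuple, set
\[
\theta_j=\min\Big(\frac12,1-\frac1{p_j}\Big)\quad(j<n),\qquad\theta_n=\min\Big(\frac12,\frac1p\Big).
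\]
\begin{itemize}
\item[(i)] If \eqref{eq:BL} holds, then \eqref{eq:holder} holds for every $m\in\cM(\Gamma)$.
\item[(ii)] If $\dim V>\sum_j\theta_j\dim\pi_jV$ for some subspace $V\subseteq\Gamma$, then \eqref{eq:holder} fails for some $m\in\cM(\Gamma)$.
\end{itemize}
\end{theorem}

The second result identifies the minimal non-degeneracy condition. The model forms in it are the usual positive sums over Whitney multi-tiles, as in \cite{MTT,DPT}; see \eqref{eq:model}.

\begin{theorem}\label{thm:char}
For a subspace $\Gamma\subsetneq\Sigma$, consider the following statements.
\begin{itemize}
\item[(a)] $2\dim V<\sum_j\dim\pi_jV$ for every subspace $\{0\}\ne V\subseteq\Gamma$.
\item[(b)] The model forms of $\Gamma$ are uniformly bounded on $L^{p_1}\times\dots\times L^{p_n}$ for some $1<p_j<\infty$ with $\sum_{j\le n}1/p_j=1$.
\item[(c)] Estimate \eqref{eq:holder} holds for all $m\in\cM(\Gamma)$ and all H\"older tuples with $p\le2\le p_1,\dots,p_{n-1}$.
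\item[(d)] There is a H\"older tuple for which \eqref{eq:holder} holds for all $m\in\cM(\Gamma)$.
\end{itemize}
One always has $\mathrm{(a)}\Leftrightarrow\mathrm{(b)}\Rightarrow\mathrm{(c)}\Rightarrow\mathrm{(d)}$. All four statements are equivalent if $d=1$, if $n\le4$, or if $\Gamma$ is spanned by rational vectors. All four are false if $\dim\Gamma\ge nd/2$.
\end{theorem}

Let us comment on these statements.
\begin{enumerate}
\item[a)] For $d=1$, condition \eqref{eq:BL} says that the vectors of $\Gamma$ supported in a nonempty set $A$ of indices form a space of dimension less than $\sum_{j\in A}\theta_j$. By Edmonds' description of matroid polytopes \cite{Ed}, this is the range of \cite{Va}. So Theorem \ref{thm:main}(i) is new only for $d\ge2$. For $d=1$, our results show that \cite{Va} covers every subspace for which the class is bounded, with the optimal range up to its boundary.
\item[b)] The first case of fractional rank singled out in \cite{DPT} is $n=4$, $d=2$, $k=3$. Suppose that each $\pi_j$ maps $\Gamma$ onto $\R^2$. Then the class is bounded for some exponents exactly when the four lines $\Gamma\cap\ker\pi_j$ are distinct and do not all lie in one plane.
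\item[c)] For $n=3$, statement (a) means that each $\pi_j$ is injective on $\Gamma$. It fails whenever $k>d$, so in the bilinear case the condition $k/d<n/2$ is not sufficient even for generic subspaces.
\item[d)] The rank restriction $k/d<n/2$ is necessary for every subspace. In particular, the Mikhlin class containing the trilinear Hilbert transform satisfies no estimate \eqref{eq:holder}. This says nothing about individual symbols in the class.
\item[e)] The proof of Theorem \ref{thm:main}(i) gives a sparse bound, and it applies to curved singular sets.
\end{enumerate}

Two borderline questions are not answered here. We do not treat exponents on the boundary of the range; see \cite{DP} for weak type results when $n=3$ and $d=1$. Also, if $d\ge2$, $n\ge5$ and $\Gamma$ is not rational, then in general we only deduce from (d) the non-strict version of (a).

\medskip

Our starting point is the work of Benea and Bernicot \cite{BB} on a bilinear Rubio de Francia inequality for arbitrary squares, where no frequency determines another. They sort the tiles, one function at a time, into \emph{columns}, in which one frequency is pinned and the others are free. On a column one factor is bounded by its supremum and orthogonality is spent elsewhere. The levels are then summed by means of an excess in the exponent, $r>2$, after the energies have been localized. We follow this plan, with the strict inequality in \eqref{eq:BL} as the excess.

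Two further steps are needed. The first is to count, over all scales at once, the trees in which the columns of the $n$ functions meet. We do this with an entropy inequality, in place of the combinatorial argument of \cite{DPT}. The trees so obtained are wider than the columns, so the sizes used to select the columns do not control them. The second step removes this circularity by running the selection at finitely many widths.

To state what is actually proved, call a set $Z\subset(\R^d)^n$ \emph{$(\Gamma,\eps)$-flat} if
\[
\dist(\zeta-\zeta',\Gamma)\le\eps|\zeta-\zeta'|\qquad\text{for all }\zeta,\zeta'\in Z .
\]
For a cube $I$ with center $x_I$ and side $\ell_I$, and with $M=2nd$, put
\[
\chi_I(x)=\Big(1+\frac{|x-x_I|^2}{\ell_I^2}\Big)^{-M},\qquad\av f_{t,I}=\Big(\frac1{|I|}\int|f|^t\chi_I\Big)^{1/t}.
\]
A family of cubes is \emph{sparse} if its members $J$ contain pairwise disjoint subsets of measure at least $|J|/2$. Write $\Lambda_m(f_1,\dots,f_n)=\int T_m(f_1,\dots,f_{n-1})f_n$.

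\begin{proposition}\label{prop:main}
Let $\theta\in(0,\frac12]^n$ satisfy \eqref{eq:BL}, and let $1/t_j=1-\theta_j$. There is $\eps>0$ such that, for every nonempty closed $(\Gamma,\eps)$-flat set $Z\subset\Sigma$ and every $m\in\cM(Z)$,
\begin{equation}\label{eq:sparse}
|\Lambda_m(f_1,\dots,f_n)|\lesssim\sup_{\mathcal J\ \mathrm{sparse}}\ \sum_{J\in\mathcal J}|J|\prod_{j=1}^n\av{f_j}_{t_j,J}
\end{equation}
whenever $f_1,\dots,f_{n-1}$ are Schwartz functions and $f_n\in L^1\cap L^\infty$.
\end{proposition}

For non-degenerate subspaces and $d=1$, such sparse bounds are due to Culiuc, Di Plinio and Ou \cite{CDO} and to Benea and Muscalu \cite{BM}.

Section \ref{sec:model} introduces the model form, columns and trees. Section \ref{sec:size} contains the decomposition of a single function. The trees are counted in Section \ref{sec:generic}, and the widths are compared in Section \ref{sec:local}. The positive results are completed in Section \ref{sec:proof} and the negative ones in Section \ref{sec:counter}. Section \ref{sec:appl} applies Proposition \ref{prop:main} to curved singularities.

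\section{The Model Form and the Organization of the Multi-tiles}\label{sec:model}

Until the end of Section \ref{sec:proof}, $\Gamma$, $\theta$ and $Z$ are as in Proposition \ref{prop:main}. The number $\eps<1$ will be decreased finitely many times, depending only on $\Gamma$ and $\theta$. Note that $Z$ is a null set, being a Lipschitz graph over a subset of $\Gamma\neq\Sigma$. We fix
\[
\rho=2n\sqrt d,\qquad L=10n^2d\rho .
\]

\begin{definition}
A \emph{tile} is a pair $P=(I_P,c_P)$, where $I_P$ is a dyadic cube of $\R^d$ and $c_P\in r_P\Z^d$, with $r_P=1/\ell_{I_P}$. A \emph{wave packet} on $P$ is a function
\[
\phi(x)=|I_P|^{-1}e^{2\pi ic_P\cdot x}\psi\big(r_P(x-x_{I_P})\big),
\]
where $\hat\psi$ is supported in $B(0,\rho)$ and $|\psi(y)|+|\nabla\psi(y)|\le(1+|y|)^{-2M-d-2}$. We let $f(P)$ be the supremum of $|\av{f,\phi}|$ over these wave packets.

A \emph{multi-tile} is a pair $s=(I_s,c_s)$, where $I_s$ is a dyadic cube, $r_s=1/\ell_{I_s}$, $c_s\in\Sigma\cap(r_s\Z^d)^n$ and
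\[
Lr_s\le\dist(c_s,Z)\le9Lr_s .
\]
Its components are the tiles $s_j=(I_s,\pi_jc_s)$. We fix a point $\zeta_s\in Z$ nearest to $c_s$.
\end{definition}

The function $1/\chi_J$ is a polynomial. Hence, if $I_P\subseteq J$, then $\phi/\chi_J$ has the same form and frequency localization as $\phi$, now with
\begin{equation}\label{eq:weighted}
|\psi(y)|+|\nabla\psi(y)|\lesssim(1+|y|)^{-d-2}.
\end{equation}

For a finite collection $\bS$ of multi-tiles, let $\bS_j=\{s_j:s\in\bS\}$, and define the \emph{model form}
\begin{equation}\label{eq:model}
\Lambda_\bS=\Lambda_\bS(f_1,\dots,f_n)=\sum_{s\in\bS}|I_s|\prod_{j=1}^nf_j(s_j).
\end{equation}
The following reduction is that of \cite{MTT}. It is valid for any nonempty closed null set $Z$.

\begin{lemma}\label{lem:disc}
For $m\in\cM(Z)$ we have $|\Lambda_m(f_1,\dots,f_n)|\lesssim\sup_\bS\Lambda_\bS(f_1,\dots,f_n)$.
\end{lemma}

\begin{proof}
For $r\in2^\Z$, let $\beta_r$ be the indicator of $\{\dist(\cdot,Z)\le3Lr\}$, mollified at radius $Lr$. The functions $\beta_{2r}-\beta_r$ sum to $1$ off $Z$ and are supported where $2Lr\le\dist(\cdot,Z)\le8Lr$. Let $\varphi$ be a smooth function supported in $[-1,1]^d$ whose integer translates sum to $1$. For $c\in\Sigma\cap(r\Z^d)^n$ put
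\[
m_{r,c}(\xi)=m(\xi)(\beta_{2r}-\beta_r)(\xi)\prod_{j<n}\varphi\Big(\frac{\xi_j-c_j}r\Big).
\]
Then $\Lambda_m=\sum\Lambda_{m_{r,c}}$ by dominated convergence. On the support of $m_{r,c}$ we have $|\xi-c|\le\rho r/2$, so $m_{r,c}=0$ unless $Lr\le\dist(c,Z)\le9Lr$.

Take $\hat\psi\in C_c^\infty(B(0,\rho))$ equal to $1$ on $B(0,\rho/2)$. Fourier inversion gives
\[
m_{r,c}(\xi)=\int\Psi_{r,c}(y)\prod_{j=1}^n\hat\psi\Big(\frac{\xi_j-c_j}r\Big)e^{2\pi iy_j\cdot(\xi_j-c_j)/r}\,dy_1\dots dy_{n-1},
\]
where $y_n=0$ and the $\Psi_{r,c}$ are bounded in the Schwartz space. Let $g_{j,y}$ be the result of applying the $j$-th factor, as a multiplier, to $f_j$. Then $\Lambda_{m_{r,c}}=\iint\Psi_{r,c}(y)\prod_jg_{j,y}(x)\,dx\,dy$. If $x$ lies in a dyadic cube $I$ of side $1/r$, then $|g_{j,y}(x)|\lesssim(1+|y|)^{2M+d+2}f_j((I,c_j))$. Integrate in $x$ and $y$, and sum over $r$ and $c$.
\end{proof}

\subsection{Columns, Trees and the Tree Estimate}

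\begin{definition}
A \emph{top} is a pair $(J,\eta)$, with $J$ a dyadic cube and $\eta\in\R^d$. For $K\ge10\rho$, the \emph{$K$-column} with this top is
\[
\cC_K(J,\eta)=\{P:\ I_P\subseteq J,\ |c_P-\eta|\le Kr_P\}.
\]
A tile is \emph{lacunary} for $\eta$ if $|c_P-\eta|_\infty\ge10\rho r_P$. We write $\cC_K^{\rm lac}(J,\eta)$ for the set of such tiles in the column. For a finite collection $\bP$ of tiles,
\[
\size^K_\bP(f)=\sup_{(J,\eta)}\Big(\frac1{|J|}\sum_{P\in\bP\cap\cC^{\rm lac}_K(J,\eta)}|I_P|f(P)^2\Big)^{1/2}.
\]
A \emph{$K$-tree} with top $(J,\zeta)$, where $\zeta\in Z$, is a finite collection of multi-tiles $s$ with $I_s\subseteq J$ and $|c_s-\zeta|\le Kr_s$.
\end{definition}

The size is subadditive in $f$ and increasing in $K$ and $\bP$. It dominates $f(P)$ for each $P\in\bP$, as one sees from the top $(I_P,c_P-10\rho r_Pe_1)$. In a $K$-column or a $K$-tree, each spatial cube occurs $O_K(1)$ times.

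\begin{lemma}\label{lem:lac}
If $\eps$ is small, there is $K_0\ge9L$ with the following property. For any multi-tile $s$ and any $\zeta\in Z$, the tile $s_j$ is lacunary for $\pi_j\zeta$ for at least two indices $j$. If $|c_s-\zeta|>K_0r_s$, this holds for at least three indices.
\end{lemma}

\begin{proof}
The vector $v=c_s-\zeta$ has length at least $Lr_s$, and its components sum to zero. So two of them have length at least $|v|/n^2$, which proves the first claim.

Applied to lines, \eqref{eq:BL} shows that every nonzero vector of $\Gamma$ has at least three nonzero components. By compactness, there is $\delta>0$ such that every $v$ with $\dist(v,\Gamma)\le2\delta|v|$ has three components of length at least $\delta|v|$. Writing $v=(c_s-\zeta_s)+(\zeta_s-\zeta)$, we get $\dist(v,\Gamma)\le\eps|v|+18Lr_s$. Now take $\eps\le\delta$ and $K_0$ large.
\end{proof}

The point of the next estimate is that one factor, of our choice, is measured with the fixed width $K_0$, however wide the tree is.

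\begin{proposition}\label{prop:tree}
Let $K\ge K_0$ and let $\cT$ be a $K$-tree with top $(J,\zeta)$. For every index $i$,
\[
\Lambda_\cT\lesssim_K|J|\,\size^{K_0}_{\cT_i}(f_i)\prod_{j\ne i}\size^K_{\cT_j}(f_j).
\]
\end{proposition}

\begin{proof}
Using Lemma \ref{lem:lac}, assign to each $s\in\cT$ a pair of lacunary indices, which avoids $i$ whenever $|c_s-\zeta|>K_0r_s$. On the multi-tiles with a given pair, apply the Cauchy--Schwarz inequality to these two factors and bound the others by their suprema. If the pair contains $i$, the tiles $s_i$ involved belong to $\cC_{K_0}^{\rm lac}(J,\pi_i\zeta)$.
\end{proof}

\section{Sizes and Energies}\label{sec:size}

This section concerns one function at a time, and $Z$ plays no role in it. The arguments are variants of those in \cite{MTT,DPT}. We fix $K\ge K_0$, on which the constants may depend, and a finite collection $\bP$ of tiles whose spatial cubes lie in a dyadic cube $I_0$. The energy of a finite family $\fF$ of tops will be measured by the $L^n$ norm of its counting function
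\[
\cN_\fF=\sum_{(J,\eta)\in\fF}\one_J .
\]
We use the John--Nirenberg lemma in the following form.

\begin{lemma}\label{lem:JN}
Let $\mathcal I$ be a finite family of dyadic cubes, let $a_I\ge0$, and put $G_J=\sum_{I\in\mathcal I,\,I\subseteq J}a_I\one_I$. If $|\{G_J>A\}|\le|J|/2$ for all $J\in\mathcal I$, then $\|G_J\|_u\lesssim_uA|J|^{1/u}$ for all dyadic $J$ and $1\le u<\infty$.
\end{lemma}

\begin{proof}
By passing to maximal cubes we may assume $J\in\mathcal I$. The maximal $I\in\mathcal I$ with $\sum_{I\subseteq I'\subseteq J}a_{I'}>A$ partition $\{G_J>A\}$, and $G_J\le A+\sum_IG_I$, the sum running over these cubes. By induction, $|\{G_J>iA\}|\le2^{-i}|J|$ for all integers $i\ge1$.
\end{proof}

\begin{proposition}\label{prop:size}
For $1<t\le2$ we have $\size^K_\bP(f)\lesssim\sup_{P\in\bP}\av f_{t,I_P}$.
\end{proposition}

\begin{proof}
We use the discrete Littlewood--Paley inequality (see \cite{FJ}): if the functions $\psi_I$ have mean zero and $|\psi_I|+\ell_I|\nabla\psi_I|\le|I|^{-1}(1+|x-x_I|/\ell_I)^{-d-2}$, then
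\[
\Big\|\Big(\sum_I|\av{g,\psi_I}|^2\one_I\Big)^{1/2}\Big\|_t\lesssim\|g\|_t .
\]
Fix a top $(J,\eta)$, let $\bP'=\bP\cap\cC_K^{\rm lac}(J,\eta)$, and choose wave packets with $|\av{f,\phi_P}|\ge f(P)/2$. Let $J'$ be the spatial cube of a tile of $\bP'$. For $P\in\bP'$ with $I_P\subseteq J'$, the function $e^{-2\pi i\eta\cdot x}\phi_P/\chi_{J'}$ has mean zero by lacunarity. By \eqref{eq:weighted}, it obeys the required bounds up to a constant. Hence
\[
\Big\|\Big(\sum_{P\in\bP',\,I_P\subseteq J'}f(P)^2\one_{I_P}\Big)^{1/2}\Big\|_t\lesssim\|f\chi_{J'}\|_t\le|J'|^{1/t}\av f_{t,J'} .
\]
Conclude by Chebyshev's inequality and Lemma \ref{lem:JN} with $u=1$.
\end{proof}

\subsection{Decomposition Lemmas}

\begin{lemma}\label{lem:dec}
Suppose that $\av g_{2,I_P}\le B$ for all $P\in\bP$, and let $\lambda>0$. There is a finite family $\fF$ of tops, with cubes in $I_0$, such that
\[
\|\cN_\fF\|_n\lesssim(B/\lambda)^2|I_0|^{1/n},
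\]
and the collection $\bP'$ of tiles of $\bP$ outside the corresponding $K$-columns satisfies $\size^K_{\bP'}(g)\le\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\size_\bP^K(g)\le2\lambda$. The general case follows by applying this one with $2^i\lambda$, for $i$ decreasing to $0$, and summing a geometric series.

Treat the $2d$ directions $u=\pm e_1,\dots,\pm e_d$ one after another. Call a top $(J,\eta)$ eligible if $J$ is the spatial cube of a tile of $\bP$, and the set $T$ of remaining tiles $P\in\cC_K(J,\eta)$ with $u\cdot(c_P-\eta)\ge10\rho r_P$ satisfies
\begin{equation}\label{eq:elig}
\sum_{P\in T}|I_P|g(P)^2\ge\frac{\lambda^2}{2d}|J| .
\end{equation}
The eligible $\eta$ form a compact set. Select an eligible top with $u\cdot\eta$ maximal, record $T$ and its top $(J_T,\eta_T)$, and remove the entire column $\cC_K(J_T,\eta_T)$. Repeat until no top is eligible. After all directions have been treated, the remaining tiles have size at most $\lambda$. Indeed, a top violating this bound would yield an eligible one on passing to a maximal spatial cube and to one direction.

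Now fix $u$, and consider only the sets $T$ recorded for this direction. We claim that
\begin{equation}\label{eq:sep}
P\in T,\quad P'\in T',\quad r_{P'}\ge Kr_P,\quad|c_P-c_{P'}|\le4\rho r_{P'}\quad\Longrightarrow\quad I_{P'}\cap J_T=\emptyset .
\end{equation}
The hypotheses give $|\eta_T-c_{P'}|\le5\rho r_{P'}$. Hence $u\cdot\eta_T>u\cdot\eta_{T'}$, and $T$ was selected before $T'$. If $I_{P'}$ met $J_T$, then $P'$ would belong to $\cC_K(J_T,\eta_T)$ and would already have been removed. This proves \eqref{eq:sep}.

Let $J$ be the spatial cube of a tile of $\bP$. In the sums below, $T$ runs over the recorded sets with $J_T\subseteq J$, and $P,P'$ over their tiles. Choose $b_P=\av{g,\phi_P}$ with $g(P)/2\le|b_P|\le2\lambda$, and put $\psi_P=\phi_P/\chi_J$ and $X=\sum_P|I_P||b_P|^2$. Then
\begin{equation}\label{eq:X}
\lambda^2\sum_T|J_T|\lesssim X\le\|g\chi_J\|_2\,\Big\|\sum_P|I_P|b_P\psi_P\Big\|_2 ,
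\end{equation}
where the first inequality comes from \eqref{eq:elig}. Expand the square of the last norm. If $r_P\le r_{P'}$, then $\av{\psi_P,\psi_{P'}}=0$ unless $|c_P-c_{P'}|\le2\rho r_{P'}$, and
\[
|I_P||I_{P'}||\av{\psi_P,\psi_{P'}}|\lesssim\int_{I_{P'}}\big(1+r_P|x-x_{I_P}|\big)^{-d-2}dx .
\]
By Schur's test, the pairs with $r_P\le r_{P'}<Kr_P$ contribute $O(X)$.

Fix $P\in T$, and consider the $P'$ with $r_{P'}\ge Kr_P$ and $|c_P-c_{P'}|\le2\rho r_{P'}$. By \eqref{eq:sep}, their spatial cubes lie outside $J_T$. These cubes have bounded overlap, because \eqref{eq:sep} also applies to any two such tiles whose scales differ by a factor of at least $K$. So the remaining pairs contribute at most a constant times
\[
\lambda^2\sum_T\sum_{I\subseteq J_T}|I|\Big(1+\frac{\dist(I,J_T^c)}{\ell_I}\Big)^{-2}\lesssim\lambda^2\sum_T|J_T|\lesssim X .
\]
Here we used that the cubes of side $\ell$ contribute $O(\ell\,\ell_{J_T}^{d-1})$ to the inner sum.

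Thus \eqref{eq:X} gives $\sum_T|J_T|\lesssim\lambda^{-2}\|g\chi_J\|_2^2\le(B/\lambda)^2|J|$. Chebyshev's inequality and Lemma \ref{lem:JN}, with exponent $n$, finish the proof.
\end{proof}

\begin{proposition}\label{prop:levels}
Let $1<t\le2$ and $q>t'$. Suppose that $\av f_{t,I_P}\le1$ and $f(P)>0$ for all $P\in\bP$. Then each tile of $\bP$ can be given a \emph{level} in $\N=\{0,1,\dots\}$ so that the collection $\bP^a$ of tiles of level $a$ has the following properties:
\begin{itemize}
\item[(a)] $\size^K_{\bP^a}(f)\lesssim2^{-a}$;
\item[(b)] $\bP^a$ is covered by the $K$-columns of a family $\fF_a$ of tops, with cubes in $I_0$, such that $\|\cN_{\fF_a}\|_n\lesssim2^{qa}|I_0|^{1/n}$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $2+\frac{2-t}{t-1}=t'<q$, there is $t_0\in(1,t)$ with $2+\frac{t_0(2-t)}{t-t_0}\le q$. Given $a$, put $\lambda=2^{-a}$, $h=\lambda^{-t_0/(t-t_0)}$ and $g=f\one_{\{|f|\le h\}}$. For $P\in\bP$,
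\[
\av{f-g}_{t_0,I_P}\le\lambda,\qquad\av g_{2,I_P}^2\le h^{2-t}\le\lambda^{2-q}.
\]
Let $\fF_a$ be given by Lemma \ref{lem:dec} for $g$, $\lambda$ and the whole of $\bP$. Its counting function is bounded as in (b). By Proposition \ref{prop:size} applied to $f-g$, the size of $f$ on the tiles outside its columns is $O(2^{-a})$.

Define the level of $P$ as the least $a$ such that $P$ lies in a column of $\fF_a$. It is finite because $f(P)>0$. For $a\ge1$, property (a) holds because $\bP^a$ avoids the columns of $\fF_{a-1}$. For $a=0$ it is Proposition \ref{prop:size}.
\end{proof}

\section{Generic Estimate for the Model Form}\label{sec:generic}

Fix $\kappa\in(0,\frac14)$ so small that $\vartheta=(1-3\kappa)\theta$ still satisfies \eqref{eq:BL}. We first convert this condition into a metric one. The choice of bases in the proof is borrowed from Bennett, Carbery, Christ and Tao \cite{BCCT}.

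\begin{lemma}\label{lem:norms}
There exist $\eps_0>0$, a Hilbert norm $|\cdot|_*$ on $(\R^d)^n$ and Hilbert norms $|\cdot|_{(j)}$ on $\R^d$ such that
\begin{align}
|\xi_j|_{(j)}&\le|\xi|_*&&\text{for all $\xi$ and $j$},\label{eq:contr}\\
|\xi|_*^2&\le\sum_j\vartheta_j|\xi_j|_{(j)}^2&&\text{whenever }\dist(\xi,\Gamma)\le\eps_0|\xi| .\label{eq:cone}
\end{align}
\end{lemma}

\begin{proof}
The case $\Gamma=\{0\}$ is trivial. Let $k=\dim\Gamma\ge1$, and choose $\delta>0$ so that $\vartheta'=(1-\delta)\vartheta$ satisfies \eqref{eq:BL}. Regard $\pi_j$ as a map from $\Gamma$ onto $\pi_j\Gamma$. For a symmetric operator $A\ge\mathrm{Id}$ on $\Gamma$, put
\[
A_j=\pi_jA\pi_j^*,\qquad F(A)=\sum_j\vartheta_j'\log\det A_j-\log\det A .
\]
We claim that $F(A)\to\infty$ as $\|A\|\to\infty$. Let $\lambda_1\ge\dots\ge\lambda_k\ge\lambda_{k+1}:=1$ be the eigenvalues of $A$. It suffices to consider a sequence along which the corresponding orthonormal eigenvectors converge, say to $v_1,\dots,v_k$. Let $V_i$ be the span of $v_1,\dots,v_i$, and let $B_j=\{i:\pi_jv_i\notin\pi_jV_{i-1}\}$. The vectors $\pi_jv_i$, $i\in B_j$, form a basis of $\pi_j\Gamma$. Discarding the other terms in the spectral decomposition of $A$, we obtain $\det A_j\gtrsim\prod_{i\in B_j}\lambda_i$ far enough along the sequence. Since $\#(B_j\cap[1,i])=\dim\pi_jV_i$, summation by parts gives
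\[
F(A)\ge\sum_{i=1}^k\Big(\sum_j\vartheta_j'\dim\pi_jV_i-i\Big)\log\frac{\lambda_i}{\lambda_{i+1}}-C\ge c\log\lambda_1-C
\]
with $c>0$. This proves the claim.

Let $A$ minimize $F$. For $\gamma\in\Gamma$, the derivative of $F(A+\tau\gamma\otimes\gamma)$ at $\tau=0$ is nonnegative, that is,
\[
\av{A^{-1}\gamma,\gamma}\le\sum_j\vartheta_j'\av{A_j^{-1}\gamma_j,\gamma_j}.
\]
Moreover $\av{A_j^{-1}\gamma_j,\gamma_j}\le\av{A^{-1}\gamma,\gamma}$, because $U=A_j^{-1/2}\pi_jA^{1/2}$ satisfies $UU^*=\mathrm{Id}$.

Let $|\cdot|_{(j)}^2$ be any positive definite extension of $\av{A_j^{-1}\cdot,\cdot}$ to $\R^d$. For $\xi=\gamma+\nu$ with $\gamma\in\Gamma$ and $\nu\perp\Gamma$, put $|\xi|_*^2=(1+\delta)\av{A^{-1}\gamma,\gamma}+C|\nu|^2$. If $C$ is large, \eqref{eq:contr} follows from $(a+b)^2\le(1+\delta)a^2+(1+\delta^{-1})b^2$. On $\Gamma$ we have $|\gamma|_*^2\le(1-\delta^2)\sum_j\vartheta_j|\gamma_j|_{(j)}^2$, and \eqref{eq:cone} follows by compactness.
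\end{proof}

\subsection{Counting Points and Trees}

We will use a formula of Guo, Shamai and Verd\'u \cite{GSV}. Let $X$ take finitely many values in a Euclidean space, and let $G$ be an independent standard Gaussian vector. Then the Shannon entropy of $X$ is
\begin{equation}\label{eq:mmse}
H(X)=\frac12\int_0^\infty e(X,\sigma)\,d\sigma,\qquad e(X,\sigma)=\E\big|X-\E[X\mid\sqrt\sigma X+G]\big|^2 .
\end{equation}
Indeed, by \cite[Theorem 2]{GSV}, $\frac12e(X,\sigma)$ is the derivative of the mutual information of $X$ and $\sqrt\sigma X+G$, which increases from $0$ to $H(X)$.

Entropy proofs of Brascamp--Lieb inequalities are due to Carlen and Cordero-Erausquin \cite{CC} and to Lehec \cite{Le}, among others. That Gaussian arguments tolerate small perturbations away from the critical exponent was observed by Bennett, Carbery and Tao \cite{BCT}. We need a version with no dependence on the range of distances in the set.

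\begin{lemma}\label{lem:count}
Every finite $(\Gamma,\eps_0)$-flat set $S\subset(\R^d)^n$ satisfies $\#S\le\prod_j(\#\pi_jS)^{\vartheta_j}$.
\end{lemma}

\begin{proof}
Use the norms of Lemma \ref{lem:norms}. Let $X=(X_1,\dots,X_n)$ be uniformly distributed on $S$, and let $Y=\sqrt\sigma X+G$. Let $X'$ be a conditionally independent copy of $X$ given $Y$. Since \eqref{eq:cone} applies to $X-X'$,
\[
e(X,\sigma)=\frac12\E|X-X'|_*^2\le\frac12\sum_j\vartheta_j\E|X_j-X_j'|_{(j)}^2=\sum_j\vartheta_j\E\big|X_j-\E[X_j\mid Y]\big|_{(j)}^2 .
\]
By \eqref{eq:contr}, the covariance of $\pi_jG$ is at most the identity. So there is an independent Gaussian vector $G_j$ such that $\pi_jG+G_j$ is standard. The observation $\sqrt\sigma X_j+\pi_jG+G_j$ is a function of $(Y,G_j)$, and $\E[X_j\mid Y,G_j]=\E[X_j\mid Y]$. Hence the $j$-th expectation on the right is at most $e(X_j,\sigma)$. Integrating in $\sigma$ and using \eqref{eq:mmse},
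\[
\log\#S=H(X)\le\sum_j\vartheta_jH(X_j)\le\sum_j\vartheta_j\log\#\pi_jS .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:generic}
If $\eps$ is small, there is $D\ge2$ such that the following holds for all $K\ge K_0$. Let $\bS$ be a finite collection of multi-tiles, and suppose that each $\bS_j$ is covered by the $K$-columns of a finite family $\fF_j$ of tops. Then, for every index $i$,
\[
\Lambda_\bS\lesssim_K\size^{K_0}_{\bS_i}(f_i)\prod_{j\ne i}\size^{DK}_{\bS_j}(f_j)\ \int\prod_{j=1}^n\cN_{\fF_j}^{\vartheta_j}.
\]
\end{proposition}

\begin{proof}
Select a remaining multi-tile $s$ with $|I_s|$ maximal. Remove all remaining $s'$ with $I_{s'}\subseteq I_s$ and $|c_{s'}-\zeta_s|\le DKr_{s'}$; these include $s$. Repeating this, we partition $\bS$ into $DK$-trees with tops $(I_s,\zeta_s)$. By Proposition \ref{prop:tree}, it is enough to show that, for every $x$, at most $\prod_j\cN_{\fF_j}(x)^{\vartheta_j}$ selected multi-tiles $s$ have $x\in I_s$.

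For each such $s$, choose tops $(J_j,\eta_j)\in\fF_j$ whose columns contain $s_j$, and put $\eta(s)=(\eta_1,\dots,\eta_n)$. Then $x\in J_j$ and $|\eta(s)-\zeta_s|\le2nKr_s$.

Let $s,s'$ be two such multi-tiles, with $s$ selected first. Then $I_{s'}\subseteq I_s$, so $r_{s'}\ge r_s$. Since $s'$ was not removed with $s$, we have $|\zeta_s-\zeta_{s'}|\ge(D-1)Kr_{s'}$. Therefore
\[
\big|(\eta(s)-\eta(s'))-(\zeta_s-\zeta_{s'})\big|\le\frac{4n}{D-1}|\zeta_s-\zeta_{s'}| .
\]
Take $\eps$ and $1/D$ small in terms of $\eps_0$ and $n$; this choice does not depend on $K$. Then the points $\eta(s)$ are distinct and form a $(\Gamma,\eps_0)$-flat set. Its $j$-th projection has at most $\cN_{\fF_j}(x)$ elements, and Lemma \ref{lem:count} applies.
\end{proof}

\section{The Localized Estimate}\label{sec:local}

Proposition \ref{prop:generic} asks for columns of width $K$ and sizes of width $DK$, whereas Proposition \ref{prop:levels} supplies both at the same width. We therefore compare the levels obtained at several widths. Either two consecutive widths give nearly the same levels, or the levels at width $K_0$ are so high that a single factor pays for all the trees.

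\begin{proposition}\label{prop:local}
Let $\bS$ be a finite collection of multi-tiles whose spatial cubes lie in a dyadic cube $I_0$. Then
\[
\Lambda_\bS\lesssim|I_0|\prod_{j=1}^n\sup_{s\in\bS}\av{f_j}_{t_j,I_s}.
\]
\end{proposition}

\begin{proof}
Discard the multi-tiles with a vanishing term, and normalize the suprema to be $1$. Put $q_j=(1+\kappa)/\theta_j$, so that $q_j>t_j'$ and $\vartheta_jq_j\le1-2\kappa$. Fix an integer $N$ with $(1-\kappa)^N\le\frac1{2n}$, and let $K_l=D^lK_0$.

For $0\le l\le N$, apply Proposition \ref{prop:levels} to each $f_j$ and $\bS_j$, with width $K_l$ and exponents $t_j,q_j$. This assigns to each $s\in\bS$ a vector of levels $a^l(s)\in\N^n$. Write $|a|$ for the sum of the entries of $a$. The components of the multi-tiles with $a^l(s)=a$ are covered by $K_l$-columns, and by H\"older's inequality on $I_0$ the corresponding counting functions satisfy
\begin{equation}\label{eq:counting}
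\int\prod_j\cN_{\fF_j}^{\vartheta_j}\lesssim2^{(1-2\kappa)|a|}|I_0| .
\end{equation}
We split $\bS$ into two parts.

\begin{itemize}
\item[(i)] Consider the $s$ for which $|a^{l+1}(s)|\ge(1-\kappa)|a^l(s)|$ for some $l<N$. Group them according to the least such $l$ and the vectors $a=a^l(s)$ and $b=a^{l+1}(s)$. On a group, the size of $f_j$ at width $K_{l+1}=DK_l$, and hence also at width $K_0$, is $O(2^{-b_j})$. By Proposition \ref{prop:generic} with $K=K_l$ and by \eqref{eq:counting}, the group contributes at most a constant times
\[
2^{(1-2\kappa)|a|-|b|}|I_0|\le2^{-\kappa|b|}|I_0| .
\]
For each $b$ there are $O((1+|b|)^n)$ possible vectors $a$. So the sum over the groups is $O(|I_0|)$.

\item[(ii)] The other $s$ satisfy $|a^N(s)|\le\frac1{2n}|a^0(s)|$. Group them according to $a=a^N(s)$ and $b=a^0(s)$, and choose $i$ with $b_i\ge|b|/n$. Apply Proposition \ref{prop:generic} with $K=K_N$ and this index $i$. The size of $f_i$ at width $K_0$ is $O(2^{-b_i})$, and the other sizes are $O(1)$ by Proposition \ref{prop:size}. The group contributes at most a constant times
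\[
2^{|a|-|b|/n}|I_0|\le2^{-|b|/(2n)}|I_0| ,
\]
which is summable in the same way.
\end{itemize}
Only the widths $K_0,\dots,K_{N+1}$ were used, so the constants depend only on $\Gamma$ and $\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(i)}\label{sec:proof}

\subsection*{Step: Selection of the spatial cubes}
We prove Proposition \ref{prop:main}. By Lemma \ref{lem:disc}, it suffices to bound $\Lambda_\bS$ by the right side of \eqref{eq:sparse}, for $\bS$ finite and all $f_j\neq0$. For dyadic cubes $I\subseteq J$ we have $\chi_I/|I|\lesssim\chi_J/|J|$ outside $3J$. Hence
\[
\av f_{t,I}^t\lesssim\inf_I\mathbf M(|f|^t\one_{3J})+\av f_{t,J}^t ,
\]
where $\mathbf M$ is the Hardy--Littlewood maximal operator. Define the children of $J$ as the maximal dyadic $I\subseteq J$ such that $\av{f_j}_{t_j,I}>C\av{f_j}_{t_j,J}$ for some $j$. If $C$ is large, the weak type $(1,1)$ inequality shows that they cover at most half of $J$.

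Start from the maximal cubes among the $I_s$ and take children repeatedly. This produces a sparse family $\mathcal J$. Assign each $s$ to the smallest $J\in\mathcal J$ containing $I_s$; then $\av{f_j}_{t_j,I_s}\le C\av{f_j}_{t_j,J}$ for all $j$. Applying Proposition \ref{prop:local} for each $J$, we obtain
\begin{equation}\label{eq:modelsparse}
\Lambda_\bS\lesssim\sum_{J\in\mathcal J}|J|\prod_j\av{f_j}_{t_j,J}.
\end{equation}
This proves Proposition \ref{prop:main}.

\subsection*{Step: From the sparse bound to $L^p$}
Let the H\"older tuple satisfy the hypothesis of Theorem \ref{thm:main}(i). Decrease each $\theta_j$ slightly, keeping \eqref{eq:BL}. Then $t_j<p_j$ for $j<n$, and $t_n<p'$ if $p>1$. We deduce \eqref{eq:holder} from \eqref{eq:sparse}, for any $Z$ as in Proposition \ref{prop:main} and in particular for $Z=\Gamma$. With $\mathbf M_tf=(\mathbf M|f|^t)^{1/t}$, we have
\begin{equation}\label{eq:max}
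\av f_{t,J}\lesssim(1+|x-x_J|/\ell_J)^d\,\mathbf M_tf(x)\qquad\text{for all }x\in\R^d .
\end{equation}
So the right side of \eqref{eq:sparse} is $\lesssim\int\prod_{j\le n}\mathbf M_{t_j}f_j$. For $p>1$, we conclude by H\"older's inequality, the maximal theorem and duality.

Let $p\le1$. Put $T=T_m(f_1,\dots,f_{n-1})$, $G=\prod_{j<n}\mathbf M_{t_j}f_j$ and $b_J=\prod_{j<n}\av{f_j}_{t_j,J}$. By \eqref{eq:max}, $G(x)\gtrsim b_J(1+|x-x_J|/\ell_J)^{-nd}$. If $|f_n|\le G^{p-1}$, the decay of $\chi_J$ therefore gives $\av{f_n}_{t_n,J}\lesssim b_J^{p-1}$. Taking the supremum in \eqref{eq:sparse} over such $f_n$ with compact support,
\[
\int|T|G^{p-1}\lesssim\sup_{\mathcal J}\sum_{J\in\mathcal J}|J|b_J^p\lesssim\int G^p .
\]
Finally,
\[
\int|T|^p\le\Big(\int|T|G^{p-1}\Big)^p\Big(\int G^p\Big)^{1-p}\lesssim\int G^p\lesssim\prod_{j<n}\|f_j\|_{p_j}^p .
\]
This proves Theorem \ref{thm:main}(i). In Theorem \ref{thm:char}, it gives (a)$\Rightarrow$(c)$\Rightarrow$(d). The implication (a)$\Rightarrow$(b) follows from \eqref{eq:modelsparse} with $t_j=2$ and $p_j=n$.

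\section{Proof of Theorems \ref{thm:main}(ii) and \ref{thm:char}}\label{sec:counter}

Fix a H\"older tuple, and let $\|T_m\|$ be the best constant in \eqref{eq:holder}. By Fatou's lemma it is lower semicontinuous on the Fr\'echet space $\cM(\Gamma)$. If it is finite everywhere, Baire's theorem shows that it is bounded on bounded sets. So it suffices to construct bounded families of symbols along which $\|T_m\|$ is unbounded.

We use Kahane's theorem \cite{Ka}: for odd $B$ there are polynomials
\[
g_B(y)=B^{-1/2}\sum_{|b|<B/2}u_be^{2\pi iby},\qquad|u_b|=1,
\]
such that $\|g_B\|_\infty\to1$ as $B\to\infty$.

Given a nonzero subspace $V\subseteq\Gamma$, put $k=\dim V$, $W_j=\pi_jV$, $k_j=\dim W_j$, and
\[
W=\{\xi\in\Sigma:\ \xi_j\in W_j\text{ for all }j<n\}\supseteq V .
\]
For $j<n$ choose a basis $(e_{j,i})_i$ of $W_j$. These bases give coordinates on $W$. Let $\mathcal L\subset W$ be the lattice of points with integer coordinates, and let $C_0$ be its covering radius. For $w\in W$ and odd $R$, let $S_R(w)$ be the set of $\alpha\in\mathcal L$ with all coordinates in $(-R/2,R/2)$ and $\dist(\alpha,V+w)\le C_0$.

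For fixed $w$ and large $R$ we have $\#S_R(w)\gtrsim R^k$. The components $\alpha_n$ have length $O(R)$ and lie within $O(1)$ of $W_n$, so they meet $O(R^{k_n})$ cubes $Q$ of the unit grid. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fibres}
\sum_Q\#\{\alpha\in S_R(w):\alpha_n\in Q\}^2\gtrsim R^{2k-k_n}.
\end{equation}

\subsection{One Scale}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\varphi$ be a Schwartz function with $\varphi(0)=1$ and spectrum in a small ball. Put $f_j(x)=\varphi(x)\prod_ih_j(e_{j,i}\cdot x)$, where $h_j=R^{1/2}g_R$ if $p_j\ge2$, and $h_j(y)=\sum_{|b|<R/2}e^{2\pi iby}$ if $p_j<2$. Then $\|f_j\|_{p_j}\lesssim R^{\theta_jk_j}$.

Let $m$ be a sum of translates of a fixed small bump, equal to $1$ near its center, placed at the points of $S_R(0)$ and multiplied by unimodular constants. These symbols have bounded derivatives and are supported within $O(1)$ of $\Gamma$, so they are bounded in $\cM(\Gamma)$. Given any signs $\epsilon_\alpha$, we can choose the constants so that
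\[
T_m(f_1,\dots,f_{n-1})(x)=\varphi(x)^{n-1}\sum_{\alpha\in S_R(0)}\epsilon_\alpha e^{-2\pi i\alpha_n\cdot x}.
\]

If all signs are $+$, this function has modulus $\gtrsim R^k$ when $|x|\le c$ and the projection of $x$ on $W_n$ has length at most $c/R$. Its $L^p$ norm is then $\gtrsim R^{k-k_n/p}$.

Alternatively, take independent random signs indexed by the unit cube $Q$ containing $\alpha_n$. For $|x|\le c$, the terms belonging to one cube have nearly the same phase. Khintchine's inequality and \eqref{eq:fibres} then give a choice of signs with $L^p$ norm $\gtrsim R^{k-k_n/2}$.

The better of the two choices yields $\|T_m\|\gtrsim R^{k-\sum_j\theta_jk_j}$, which is unbounded.
\end{proof}

\subsection{Many Scales}

Call a nonzero $V\subseteq\Gamma$ \emph{critical} if $2k=\sum_jk_j$, and \emph{supercritical} if $2k>\sum_jk_j$. From now on we assume (d), for the tuple fixed above. By Theorem \ref{thm:main}(ii), there is no supercritical subspace. It remains to exclude the critical ones.

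We may test $T_m$ on trigonometric polynomials with arbitrary real frequencies, provided that $m$ is smooth near the finitely many points of $\Sigma$ involved. If $\|f\|_{p,*}^p$ denotes the mean value of $|f|^p$, and $\|f\|_{\infty,*}=\|f\|_\infty$, then
\begin{equation}\label{eq:transfer}
\|T_m(f_1,\dots,f_{n-1})\|_{p,*}\lesssim\|T_m\|\prod_{j<n}\|f_j\|_{p_j,*}.
\end{equation}
To see this, apply $T_m$ to the functions $f_j\varphi(\cdot/R)$. The result is $\varphi(x/R)^{n-1}T_m(f_1,\dots,f_{n-1})(x)$, up to an error $O(R^{-1}(1+|x|/R)^{-A})$ for any $A$. Divide by $R^{d/p}$ and let $R\to\infty$.

The first lemma is a version of Kesler's example for a degenerate line; compare \cite[Section 7]{Va}.

\begin{lemma}\label{lem:line}
Under (d), we have $W\not\subseteq\Gamma$ for every nonzero $V\subseteq\Gamma$.
\end{lemma}

\begin{proof}
Otherwise, after relabeling the inputs, $\Gamma$ contains $v=(e,0,\dots,0,-e)$ for some $e\ne0$. Let $w\in\Sigma$ have $w_2=e$, $w_n=-e$ and its other components zero. Then $w\notin\Gamma$, since the span of $v$ and $w$ would be supercritical. Put $\Delta(\xi)=\dist(\xi,\Gamma)/\dist(w,\Gamma)$, so that $\Delta(tv+\tau w)=|\tau|$. We write $y=e\cdot x$ and take $f_j=1$ for $2<j<n$.

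Suppose first that one of $p_2,\dots,p_{n-1}$ is finite; we may assume it is $p_2$. Let $Q=4^N$ and
\[
f_1=Q^{-1/2}\sum_{0\le b<Q}e^{\pi ib^2/Q}e^{2\pi iby/Q},\qquad f_2=\sum_{N<l\le2N}e^{2\pi i2^{-l}y}.
\]
By van der Corput's second derivative test, $\|f_1\|_\infty\lesssim1$, and the same bound holds if the range of $b$ is translated. By lacunarity, $\|f_2\|_{p_2,*}\lesssim N^{1/2}$. Take $\psi\in C_c^\infty((\frac34,\frac32))$ with $\psi(1)=1$. With $t=\xi_1\cdot e/|e|^2$, put
\[
m(\xi)=\sum_{N<l\le2N}\psi\big(2^l\Delta(\xi)\big)\,e^{\pi iQ((t+2^{-l})^2-t^2)} .
\]
The phases are affine in $t$ and $Q2^{-l}\le2^l$, so these symbols are bounded in $\cM(\Gamma)$. The output $h$ is a sum of $N$ copies of $f_1$, with the range of $b$ translated by the integers $Q2^{-l}$. Hence $\|h\|_\infty\lesssim N$. The coefficients with $Q/2\le b<Q$ show that $\|h\|_{2,*}\gtrsim N$. It follows that $\|h\|_{p,*}\gtrsim N$, and $\|T_m\|\gtrsim N^{1/2}$ by \eqref{eq:transfer}. This contradicts (d).

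If $p_2=\dots=p_{n-1}=\infty$, then $p=p_1$. Take $m=\omega/\Delta\in\cM(\Gamma)$, where $\omega$ is linear, vanishes on $\Gamma$, and $\omega(w)=1$. Then $m(tv+\tau w)=\operatorname{sgn}\tau$. For $1$-periodic polynomials in $y$, with $f_2$ of mean zero and with conjugate function $\tilde f_2$, we get $\|f_1\tilde f_2\|_{p,*}\lesssim\|f_1\|_{p,*}\|f_2\|_\infty$. This would imply the false inequality $\|\tilde f_2\|_\infty\lesssim\|f_2\|_\infty$.
\end{proof}

\begin{proposition}\label{prop:crit}
Under (d), there is no critical subspace for which $W_1,\dots,W_{n-1}$ are all spanned by vectors from one lattice of $\R^d$.
\end{proposition}

\begin{proof}
Suppose that there is one, and take the $e_{j,i}$ in that lattice. Put $k^*=\dim W=2k-k_n$. Let $\psi\in C_c^\infty((-\frac12,\frac12))$ equal $1$ on $[-\frac14,\frac14]$. Choose $\Phi\in C_c^\infty(\Sigma)$ whose restriction to $W$ is the product of $\psi$ over the $k^*$ coordinates, and let $C_1$ bound $|\xi|$ on its support. By Lemma \ref{lem:line}, we can fix $w\in W$ with $\dist(w,\Gamma)\ge2(C_0+C_1)$.

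Given $N$, take $B$ odd and large, with $\|g_B\|_\infty^{N+1}\le2$. The constants below do not depend on $N$ or $B$. Put
\[
f(y)=\prod_{l=1}^{N+1}g_B(B^{-l}y),\qquad f_j(x)=\prod_if(e_{j,i}\cdot x+\tau_{j,i}),
\]
where the $\tau_{j,i}$ are independent and uniform in $[0,B^{N+1}]$. Then $\|f_j\|_\infty\lesssim1$.

Fix $l\le N$ and let $R=B^l$. By uniqueness of balanced expansions in base $B$, the product of the first $l$ factors of $f$ is $R^{-1/2}\sum_{|a|<R/2}u_{l,a}e^{2\pi iay/R}$, with $|u_{l,a}|=1$. The product of the other factors is bounded by $2$ and has mean square $1$. Its coefficients have equal moduli, and its frequencies $\beta$ are all the points of $B^{-N-1}\Z$ with $|R\beta|<\frac12$. Let $c_l$ be the result of applying the multiplier $\psi(R\beta)$ to this second product. Then $|c_l|\lesssim1$, and the mean of $|c_l|^2$ is at least $\frac13$. Consequently $H_l(x)=\prod_{j,i}c_l(e_{j,i}\cdot x+\tau_{j,i})$ satisfies
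\begin{equation}\label{eq:Hl}
|H_l(x)|\lesssim1,\qquad\E|H_l(x)|^2\gtrsim1\qquad\text{for every }x .
\end{equation}

For $\alpha\in S_R(w)$ with coordinates $a_{j,i}$, let $U_l(\alpha)=\prod_{j,i}u_{l,a_{j,i}}e^{2\pi ia_{j,i}\tau_{j,i}/R}$. With independent random signs $\epsilon_{l,z}$, define
\[
m(\xi)=\sum_{l=1}^N\ \sum_{\alpha\in S_{B^l}(w)}\epsilon_{l,\alpha_n}\overline{U_l(\alpha)}\,\Phi(B^l\xi-\alpha).
\]
On the support of the $l$-th term, $B^l\dist(\xi,\Gamma)/\dist(w,\Gamma)\in[\frac12,\frac32]$. So these symbols are bounded in $\cM(\Gamma)$.

The frequencies of $(f_1,\dots,f_{n-1})$ lie in $W$. Since $\psi(a'-a+R\beta)=0$ for distinct integers $a,a'$, the output is the periodic function
\[
h(x)=\sum_{l=1}^NB^{-lk^*/2}H_l(x)\sum_z\epsilon_{l,z}\,\nu_{l,z}\,e^{-2\pi iz\cdot x/B^l},\qquad\nu_{l,z}=\#\{\alpha\in S_{B^l}(w):\alpha_n=z\}.
\]
The points $z$ lie in a lattice, so \eqref{eq:fibres} gives $\sum_z\nu_{l,z}^2\gtrsim B^{lk^*}$. By Khintchine's inequality, $\E|h(x)|^p\gtrsim\E(\sum_l|H_l(x)|^2)^{p/2}$. By \eqref{eq:Hl}, the variable $N^{-1}\sum_l|H_l(x)|^2$ is bounded and has expectation $\gtrsim1$. Hence $\E|h(x)|^p\gtrsim N^{p/2}$ for every $x$. Averaging over a period and using \eqref{eq:transfer}, we find a realization with $\|T_m\|\gtrsim N^{1/2}$. This contradicts (d).
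\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
We first check that Proposition \ref{prop:crit} applies in each of the cases listed, assuming (d) and the failure of (a).

If $d=1$, the lattice hypothesis is automatic. If $\dim\Gamma\ge nd/2$, then (a) fails for $V=\Gamma$. As $\Gamma$ is not supercritical, it is critical and all $W_j=\R^d$.

If $n\le4$, at most three subspaces are involved. We use the classification of triples of subspaces, which is the case $D_4$ of \cite{Ga}. It says that $\R^d$ is a direct sum of lines and planes such that each $W_j$ is the sum of its intersections with the summands, and each plane meets the three subspaces in three distinct lines. Three such lines are spanned by $e$, $e'$ and $e+e'$ for a suitable basis of the plane. This provides the lattice.

Suppose that $\Gamma$ is rational. The function $\delta(V)=\sum_j\dim\pi_jV-2\dim V$, on complex subspaces of the complexification of $\Gamma$, satisfies $\delta(V+V')+\delta(V\cap V')\le\delta(V)+\delta(V')$. So it has a largest minimizer. This subspace is invariant under all field automorphisms of $\mathbb C$, and is therefore the complexification of a rational subspace $V_0\subseteq\Gamma$. Since $V_0$ is not supercritical, the minimum is $0$. Hence $V_0$ contains every critical subspace, and is itself critical. Its projections are spanned by vectors of $\Z^d$.

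\smallskip

It remains to prove (b)$\Rightarrow$(a) for an arbitrary $\Gamma$. By Lemma \ref{lem:disc}, (b) implies (d). If (a) fails, there is thus a critical $V$, and Lemma \ref{lem:line} gives $w\in W$ with $\dist(w,\Gamma)=5L$. Fix a set $\mathcal R$ of $N$ sufficiently small numbers in $2^\Z$. For $j<n$, let $\mu_j$ be the uniform probability measure on the unit ball of $W_j$. Let $\mu_n$ be the average over $r\in\mathcal R$ of the corresponding measure for $W_n$, translated by $rw_n$. Let $g_1,\dots,g_n$ be independent stationary complex Gaussian fields on $\R^d$ with these spectral measures.

For each $r\in\mathcal R$, there are $\gtrsim r^{-k}$ points $c\in\Sigma\cap(r\Z^d)^n$ with $|c|\le\frac12$ and $\dist(c,V+rw)\le\rho r/4$. Each of them forms a multi-tile $s$ with any dyadic cube of side $1/r$. Testing with a wave packet for which $\hat\psi$ is constant on $B(0,\rho/2)$, we get $\E g_j(s_j)\gtrsim\mu_j(B(c_j,\rho r/2))^{1/2}$. Therefore
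\[
\E\prod_jg_j(s_j)\gtrsim N^{-1/2}r^{\sum_jk_j/2}=N^{-1/2}r^k .
\]
Let $I_0$ be a dyadic cube, let $\bS$ consist of these multi-tiles with $I_s\subseteq I_0$, and put $f_j=g_j\one_{3I_0}$. If $I_0$ is large enough in terms of $\mathcal R$, the decay of the wave packets shows that the same lower bound holds for the $f_j$. Summing, $\E\Lambda_\bS\gtrsim N^{1/2}|I_0|$. On the other hand, $\E\prod_j\|f_j\|_{p_j}\lesssim|I_0|$. This contradicts (b).
\end{proof}

\section{An application to multipliers with curved singularities}\label{sec:appl}

Bilinear multipliers on $\R$ that are singular along a curve were studied by Muscalu \cite{Mu} and, for Lipschitz curves, by Chen, Hsu and Lin \cite{CHL}. Since Proposition \ref{prop:main} only requires flatness, it covers singular manifolds of higher dimension as well, for all $n$ and $d$.

\begin{proposition}
Let $Z$ be a nonempty compact subset of an embedded $C^1$ submanifold of $\Sigma$. Fix a H\"older tuple and define $\theta$ as in Theorem \ref{thm:main}. If the tangent space at every point of $Z$ satisfies \eqref{eq:BL}, then \eqref{eq:holder} holds for all $m\in\cM(Z)$.
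\end{proposition}

\begin{proof}
Let $\zeta\in Z$ have tangent space $\Gamma$, and let $\eps$ be the number used for $\Gamma$ in Section \ref{sec:proof}. For small $\delta=\delta(\zeta)$, the set $Z_\zeta=Z\cap\overline{B(\zeta,3\delta)}$ is $(\Gamma,\eps)$-flat. On $B(\zeta,\delta)$ we have $\dist(\cdot,Z)=\dist(\cdot,Z_\zeta)\le\delta$. Hence $m\beta\in\cM(Z_\zeta)$ for every $\beta\in C_c^\infty(B(\zeta,\delta))$.

By compactness, we can choose finitely many such cutoffs $\beta_i$ whose sum is $1$ near $Z$. The remainder $m(1-\sum_i\beta_i)$ belongs to $\cM(\{\zeta\})$ for any $\zeta\in Z$, and a single point is flat. Section \ref{sec:proof} bounds each of these finitely many pieces.
\end{proof}

For example, if $n=3$ and the maps $\xi_1$, $\xi_2$ and $\xi_1+\xi_2$ are immersions of the manifold into $\R^d$, then \eqref{eq:holder} holds for every H\"older tuple with $p>2/3$.

\end{document}
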